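\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\hH}{\hat H}
\newcommand{\map}{\mathbf m}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ind}[1]{\mathbf 1_{\{#1\}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Universal bounds for planar maps coupled to spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study random planar maps with $n$ edges, weighted by the partition function of an arbitrary reflection positive spin system with finitely many states and positive couplings. No exact solution or small parameter is assumed. We obtain three results. First, the correction to the exponential growth of the total weight lies between $n^{-5/2-o(1)}$ and $Cn^{-3/2}$. Thus the string susceptibility exponent is never below its pure gravity value $-1/2$. Second, the map has diameter at most $n^{1/2+o(1)}$, can be cut in half by removing at most $n^{1/4+o(1)}$ vertices, and is within distance $n^{1/4+o(1)}$ of a tree. Third, every subsequential local limit is recurrent and has spectral dimension at least $4/3$. The proofs rest on writing the total weights as the moments of a self-adjoint operator.
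\end{abstract}
\maketitle

\section{Introduction and main results}

A random planar map weighted by the partition function of a spin system is a discrete model of two-dimensional gravity coupled to matter. When the weight depends only on the degrees of the faces, bijections with labelled trees make a general theory possible. For bipartite maps of this kind, Bj\"ornberg and Stef\'ansson~\cite{BS} proved that the local limit exists and is recurrent for all weights. They also showed, under a moment condition, that the spectral dimension is $4/3$ in the phase with an infinite face. With interacting spins, progress has come mostly from exactly solvable models, above all the Ising and Potts models. See \cite{Kaz,BBM} for enumeration, \cite{AMS,Chen} for local limits and recurrence, and \cite{She,Feng,OA1,OA2} for scaling limits. For a system as simple as several copies of the Ising model on the same map, no such solution is available.

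The physics literature nevertheless makes predictions for all reflection positive, or unitary, spin systems. Such a system should have central charge $\mathbf c\geq0$. The total weight of the maps with $n$ edges should behave as $\rho^{-n}n^{\gamma-2}$, where by the formula of Knizhnik, Polyakov and Zamolodchikov~\cite{KPZ}
\[
\gamma=\tfrac1{12}\Big(\mathbf c-1-\sqrt{(1-\mathbf c)(25-\mathbf c)}\Big)\in[-\tfrac12,0]
\qquad\text{for }0\leq\mathbf c\leq1.
\]
The corresponding Liouville surfaces have Hausdorff dimension at least $4$, see~\cite{DG}. In the remaining cases the map should degenerate into a tree-like object. The generic such object is the branched polymer, with $\gamma=1/2$, Hausdorff dimension $2$ and spectral dimension $4/3$; see \cite{ADJ,BGS} for background. In this picture all unitary models lie between two extremes, uniform maps and branched polymers.

We prove the inequalities behind this picture, in three parts. The first is the bound $\gamma\geq-1/2$, which we obtain for every $n$ up to a logarithmic factor (Theorem~\ref{th:count}). The second says that distances are at most $n^{1/2+o(1)}$, and that on scales above $n^{1/4+o(1)}$ the map looks like a tree (Theorem~\ref{th:geom}). The third returns to the questions of~\cite{BS}: local limits are always recurrent, and their spectral dimension is never less than $4/3$ (Theorem~\ref{th:local}).

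\subsection{Planar maps and spins}

Our maps may have loops and multiple edges. They are rooted at a corner, whose vertex is denoted by $o$. Let $\mathcal M_n$ be the set of all rooted planar maps with $n$ edges. We write $d$ for the graph distance, $B_r$ for the ball of radius $r$ around $o$, and $\vol(B_r)$ for the sum of the degrees of the vertices in this ball.

A \emph{spin system} consists of a finite set $\Sigma$, weights $\pi_\sigma>0$ for $\sigma\in\Sigma$, and a symmetric matrix $(J_{\sigma\sigma'})$ such that
\begin{equation}\label{eq:RP}
J\text{ has strictly positive entries and is positive semidefinite.}
\end{equation}
The second condition is reflection positivity across an edge~\cite{FILS}. Define
\begin{equation}
W(\map)=\sum_{\sigma\in\Sigma^{V(\map)}}\ \prod_{v\in V(\map)}\pi_{\sigma_v}\prod_{uv\in E(\map)}J_{\sigma_u\sigma_v},
\qquad Z_n=\sum_{\map\in\mathcal M_n}W(\map).
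\end{equation}
Let $M_n$ be a random element of $\mathcal M_n$ with law $\mu_n(\map)=W(\map)/Z_n$. This law is invariant under moving the root to a uniformly chosen corner.

Condition~\eqref{eq:RP} holds for the ferromagnetic Ising, Potts and clock models at every positive temperature and in every external field. It is preserved by tensor products, so any number of these models may be placed on the same map. Throughout, $c$ and $C$ denote positive constants which depend only on the spin system and may change from line to line.

\subsection{Main results}

\begin{theorem}\label{th:count}
For every spin system there is a finite, compactly supported measure $\nu$ on $[0,\infty)$ such that $Z_n=\int x^n\,\nu(dx)$ for all $n\geq0$. If $1/\rho$ is the largest point of its support, then
\begin{equation}\label{eq:main}
c\,n^{-5/2}(\log n)^{-9/2}\leq\rho^nZ_n\leq C\,n^{-3/2}\qquad\text{for all }n\geq2.
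\end{equation}
\end{theorem}

The exponent $5/2$ is optimal, since the number of rooted maps is of order $12^nn^{-5/2}$ by Tutte's formula~\cite{Tut}. The upper bound is a pointwise form of the inequality $\gamma\leq1/2$ of Durhuus, Fr\"ohlich and Jonsson \cite{DFJ,ADJ}, and we use their argument. The substance of the theorem is the moment representation and the lower bound. We know of no earlier polynomial lower bound in this generality.

\begin{theorem}\label{th:geom}
For every spin system, the following hold with probability tending to one as $n\to\infty$.
\begin{enumerate}
\item The diameter of $M_n$ is at most $C\sqrt{n\log n}$.
\item There are a tree $\mathcal T$ and a surjection $\phi:V(M_n)\to V(\mathcal T)$ such that, for all $u,v$,
\[
0\leq d(u,v)-d_{\mathcal T}(\phi(u),\phi(v))\leq n^{1/4}(\log n)^4 .
\]
\item One can remove at most $n^{1/4}(\log n)^5$ vertices so that no remaining component contains more than half of the vertices of $M_n$.
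\end{enumerate}
\end{theorem}

By (2), if distances are divided by $n^{\alpha}$ with $\alpha>1/4$, then any Gromov--Hausdorff limit is a real tree. Here $1/4$ is optimal, because uniform maps converge to the Brownian sphere on the scale $n^{1/4}$~\cite{BJM}. The exponent in (1) is attained by the self-dual Potts model with at least five states, which converges to the Brownian tree on the scale $n^{1/2}$ \cite{Feng,OA2}. Part (3) should be compared with the bound $O(n^{1/2})$ for arbitrary planar graphs~\cite{LT}. It shows that no choice of couplings in~\eqref{eq:RP} produces a flat, lattice-like phase.

Recall that rooted maps converge locally if each ball around the root is eventually constant. For an infinite map let $p(t)$ be the probability that simple random walk started at $o$ is at $o$ after $t$ steps. At each step the walk leaves along a uniformly chosen half-edge.

\begin{theorem}\label{th:local}
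For every spin system the sequence $(\mu_n)$ is tight in the local topology, and every subsequential limit is almost surely recurrent. Moreover, in every such limit, almost surely, for all large $r$ and $t$,
\[
\vol(B_r)\geq\frac{c\,r^2}{\log r}\qquad\text{and}\qquad p(2t)\leq C\deg(o)\,t^{-2/3}(\log t)^{1/3}.
\]
In particular $\liminf_{t\to\infty}\big(-2\log p(2t)/\log t\big)\geq4/3$.
\end{theorem}

As in~\cite{BS}, recurrence is deduced from the theorem of Gurel-Gurevich and Nachmias~\cite{GN}. For the complementary upper bound $2$ on the spectral dimension of limits of planar graphs, see Lee~\cite{Lee}.

We do not prove that the exponents exist, or that the whole sequence $(\mu_n)$ converges. Our proofs use that the sum in $Z_n$ is over all maps, and as written they do not cover triangulations.

\subsection{Outline}

In Section~\ref{s:op} we choose a spanning tree by first passage percolation. The probability of choosing a given tree is an integral of a product of positive semidefinite edge weights, and for this reason the contour of the tree has a self-adjoint transfer operator. Section~\ref{s:count} proves Theorem~\ref{th:count} by estimating in two ways the frequency of local minima of the contour. Section~\ref{s:geom} proves Theorem~\ref{th:geom} with a second self-adjoint operator, which runs along a branch of the dual tree. Theorem~\ref{th:local} is proved in Section~\ref{s:local}. The proofs of two routine lemmas are in the Appendix.

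\section{Trees and the transfer operator}\label{s:op}

\subsection{The geodesic tree}

Under the measure $\PP_n$ we sample $M_n$ together with its spins, and give the edges independent exponential lengths $|e|$ of mean one. (For cubic maps without spins, such lengths were used in~\cite{AB}.) We view the edges as segments, and call the distance of a point from $o$ for these lengths its \emph{label} $\ell$. Almost surely the shortest paths from $o$ to the vertices are unique and form a spanning tree $T$. For an edge $e=uv$ outside $T$ let
\[
\ell(e)=\tfrac12\big(\ell(u)+\ell(v)+|e|\big)
\]
be the largest label on $e$.

Fix the map and any spanning tree $T$, and compute the vertex labels along $T$. Then $T$ is the unique tree of shortest paths if and only if $|e|>|\ell(u)-\ell(v)|$ for all $e=uv\notin T$. This is the same as $\ell(e)>\max\{\ell(u),\ell(v)\}$. Changing variables from lengths to labels, we find that given the map and the spins, the tree and the labels have density
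\begin{equation}\label{eq:density}
\prod_{uv\in T}e^{-(\ell(v)-\ell(u))}\ind{\ell(v)>\ell(u)}
\prod_{e=uv\notin T}2e^{-(\ell(e)-\ell(u))}e^{-(\ell(e)-\ell(v))}\ind{\ell(e)>\ell(u)\vee\ell(v)}.
\end{equation}
Here $\ell(o)=0$, and in the first product $u$ is the parent of $v$.

\subsection{The contour}

Walk around $T$ starting from the root corner. This takes $2n$ steps and visits every corner of the map once before returning. A step goes \emph{up} an edge of $T$ (away from $o$), goes \emph{down} an edge of $T$, or crosses an end of an edge outside $T$. In the last case it \emph{opens} the edge at the first crossing and \emph{closes} it at the second. We record these steps by the letters $A,A^*,B,B^*$ respectively. By Mullin's bijection \cite{Mul,Ber}, rooted maps with a spanning tree correspond in this way to the words in which both the letters $A,A^*$ and the letters $B,B^*$ form well-nested systems of parentheses.

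The \emph{height} at a given time is the number of edges of $T$ between $o$ and the current vertex. The \emph{dual height} is the number of open edges. The edges outside $T$ form a spanning tree $T^*$ of the dual map, and the open ones form the path in $T^*$ from the root face to the current face. Call a word \emph{balanced} if its letters $B,B^*$ form a well-nested system of parentheses. A balanced part of the contour begins and ends in the same face.

\subsection{The operator}

Let $\cX$ be the set of finite sequences $x=(x_0,\dots,x_k)$ with entries $x_i=(\ell_i,\sigma_i)\in\RR\times\Sigma$ and $0=\ell_0<\dots<\ell_k$. We give it the measure $\pi_{\sigma_0}\prod_{i\geq1}\pi_{\sigma_i}\,d\ell_i$, and write $\bar x=x_k$. Let $\cY$ be the set of finite, possibly empty, sequences $y$ with entries $(\ell,\iota)\in\RR\times\Sigma$. Each of these entries carries Lebesgue measure times counting measure. A \emph{state} is a pair $(x,y)$. It lists the vertices on the path in $T$ from $o$ to the current vertex, and the open edges. The index $\iota$ is auxiliary.

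By~\eqref{eq:RP} there is a real matrix $a$ with $J_{\sigma\sigma'}=\sum_\iota a_{\sigma\iota}a_{\sigma'\iota}$. Put
\begin{align*}
\alpha\big((\ell,\sigma),(\ell',\sigma')\big)&=e^{-(\ell'-\ell)/2}\sqrt{J_{\sigma\sigma'}}\;\ind{\ell'>\ell},\\
\beta\big((\ell,\sigma),(\ell',\iota)\big)&=\sqrt2\,e^{-(\ell'-\ell)}a_{\sigma\iota}\,\ind{\ell'>\ell}.
\end{align*}
On the real Hilbert space $\cH=L^2(\cX\times\cY)$ define
\[
A\varphi(x,y)=\int\alpha(\bar x,u)\varphi(xu,y)\,du,\qquad
B\varphi(x,y)=\int\beta(\bar x,e)\varphi(x,ye)\,de,
\]
where $du$ and $de$ are the measures on single entries given above. Both operators are bounded, by the Cauchy--Schwarz inequality. Their adjoints are
\[
A^*\varphi(xu,y)=\alpha(\bar x,u)\varphi(x,y),\qquad B^*\varphi(x,ye)=\beta(\bar x,e)\varphi(x,y),
\]
with the value zero at height $0$ and at dual height $0$ respectively. Let
\[
H=A+A^*+B+B^*,
\]
and let $\Omega$ be the indicator of the states where both heights vanish.

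We identify a word with the corresponding product of operators. Expanding the product gives an integral over paths of states, in which time runs from left to right and each step has a weight $\alpha$ or $\beta$. Taking the adjoint reverses the paths.

\begin{proposition}\label{p:paths}
We have $Z_n=\ip{\Omega}{H^{2n}\Omega}$. More generally, let $F$ be a bounded function of the word, the labels and the spins, not depending on the auxiliary indices. Inserting $F$ in the path expansion of $\ip{\Omega}{H^{2n}\Omega}$ gives $Z_n\EE_n[F]$.
\end{proposition}

\begin{proof}
The words that contribute are those in Mullin's bijection. Each vertex contributes $\pi_\sigma$, and each edge of $T$ contributes $\alpha^2$. An edge $uv\notin T$ contributes one factor $\beta$ at each end, and summing over its auxiliary index produces $J_{\sigma_u\sigma_v}$. The product is the weight of the spins times the probability density~\eqref{eq:density}.
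\end{proof}

Although $a$ may have negative entries, the proposition shows that all such expressions are monotone in $F$. We use this without further comment.

The spectral theorem gives $Z_n=\int x^n\nu(dx)$, where $\nu$ is the spectral measure of $\Omega$ for $H^2$. This is the first claim of Theorem~\ref{th:count}. Set
\[
\lambda=\rho^{-1/2},\qquad\hH=H/\lambda,\qquad\psi_t=\hH^t\Omega,\qquad z_n=\rho^nZ_n=\|\psi_n\|^2.
\]
The sequence $(z_n)$ is non-increasing and log-convex, and $z_n^{1/n}\to1$. Hence $z_{n+1}/z_n\to1$. Also $\ip{\psi_s}{\psi_t}$ equals $z_{(s+t)/2}$ if $s+t$ is even, and is zero otherwise.

\subsection{A Gaussian bound}

We use Carne's method~\cite{Car}. If $(\xi_t)$ is simple random walk on $\mathbb Z$ and $\mathsf T_k$ are the Chebyshev polynomials, then $x^t=\EE[\mathsf T_{|\xi_t|}(x)]$. Splitting according to whether $|\xi_t|<r$ gives, for $t\geq1$ and $r>0$,
\begin{equation}\label{eq:cheb}
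x^t=q_1(x)+q_2(x),\qquad\deg q_1<r,\qquad\sup_{[-1,1]}|q_2|\leq2e^{-r^2/2t}.
\end{equation}

Let $\cH_0$ be the smallest closed subspace that contains $\Omega$ and is invariant under $A,A^*,B,B^*$ and under multiplication by bounded functions of $x$. It contains all functions supported on $\{y=\varnothing\}$, because $(A^*)^k\Omega$ is strictly positive on the part of this set with height $k$.

\begin{lemma}\label{l:gauss}
The norm of $\hH$ on $\cH_0$ is at most one. Fix either the height or the dual height. Let $H_{t,r}$ be $\lambda^{-t}$ times the sum of the words of length $t$ whose net change of this quantity is at least $r$ in absolute value. Then, on $\cH_0$,
\[
\|H_{t,r}\|\leq4t\,e^{-r^2/2t}.
\]
\end{lemma}

\begin{proof}
Let $\varphi$ be obtained from $\Omega$ by applying $m$ letters and some multiplications. By Proposition~\ref{p:paths} we have $\ip{\varphi}{H^{2n}\varphi}\leq C_\varphi Z_{n+m}$ for all $n$. The spectral measure of $\varphi$ is therefore carried by $[-\lambda,\lambda]$. Such vectors span a dense subspace of $\cH_0$, which proves the first claim.

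Each of these vectors has a definite height and dual height. Thus $\cH_0$ is invariant under the projection $P_m$ on the states where the chosen quantity equals $m$. The operator $q_1(\hH)$ changes this quantity by less than $r$, so
\[
H_{t,r}=\sum_{r\leq|i|\leq t}\ \sum_mP_m\,q_2(\hH)\,P_{m+i}.
\]
By orthogonality each inner sum has norm at most $\|q_2(\hH)\|$, and there are at most $2t$ values of $i$.
\end{proof}

\subsection{Bounds on the degrees}

The next lemma is proved in the Appendix.

\begin{lemma}\label{l:deg}
The probability that the root vertex or the root face of $M_n$ has degree at least $k$ is at most $Ce^{-ck}$, for all $n$ and $k$.
\end{lemma}

Given $\Lambda\geq2$, put
\begin{equation}\label{eq:wK}
w=\Lambda^2,\qquad K=\lceil15\Lambda^3\rceil .
\end{equation}
We call a corner \emph{irregular} if one of the following holds:
\begin{itemize}
\item its vertex or its face has degree greater than $\Lambda$;
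\item its face has an edge of length greater than $\Lambda$;
\item its vertex starts a self-avoiding path with $K$ edges and total length at most $2w$, all of whose vertices have degree at most $\Lambda$.
\end{itemize}
On the boundary of the face of any other corner, labels differ by at most $w$. Given the map, the third event has probability at most $\Lambda^K(2w)^K/K!\leq e^{-K}$. If the first event fails, the second has probability at most $\Lambda e^{-\Lambda}$. By Lemma~\ref{l:deg} and invariance under re-rooting,
\begin{equation}\label{eq:irreg}
\EE_n[\text{number of irregular corners}]\leq Cne^{-c\Lambda}.
\end{equation}

\section{The partition function}\label{s:count}

In this section we prove~\eqref{eq:main}. For the lower bound we study the operator $U_0$ which runs the contour for $N$ steps without letting it go below its initial height. We first show that $\|U_0\|^2\geq c/N$. We then observe that the kernel of $U_0$ is a rearrangement of the vector $\psi_N$. After a truncation, this bounds the squared norm by $N^{3/2}z_N$ times a power of $\log N$.

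\subsection{The upper bound}

Let $\chi(g)=\sum_n2nZ_ng^n$ for $0<g<\rho$. Take three rooted maps, each with an additional marked corner, and join their root corners by three edges to a new vertex. Root the result at the first mark. Its weight is at least a constant times the product of the three weights. The new vertex is the only vertex whose removal leaves the three marks in different components, so the construction is injective. Hence
\[
cg^3\chi(g)^3\leq\sum_n(2n)^2Z_ng^n=2g\chi'(g).
\]
Thus $(\chi^{-2})'\leq-c$ on $[\rho/2,\rho)$, and so $\chi(g)\leq C(\rho-g)^{-1/2}$ there. Take $g=\rho(1-1/N)$. Since $(z_n)$ is non-increasing, $\chi(g)\geq cN^2z_N$. Therefore $z_N\leq CN^{-3/2}$.

\subsection{Local minima of the contour}

For a set $E$ of words of a common length $t$, write $H_E=\lambda^{-t}\sum_{\omega\in E}\omega$. Fix $N\geq1$. Let $U_0=H_E$, where $E$ consists of the words of length $N$ in which every prefix has at least as many letters $A$ as $A^*$. We test $U_0$ on the vectors
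\[
\Psi_{m,L}=\sum_{s=m}^{m+L-1}\psi_s,
\]
which satisfy
\begin{equation}\label{eq:Psi}
\|\Psi_{m,L}\|^2\geq\tfrac12L^2z_{m+L},\qquad
\|(\hH-1)\Psi_{m,L}\|=\|\psi_{m+L}-\psi_m\|\leq2\sqrt{z_m}.
\end{equation}

\begin{lemma}\label{l:min}
Let $\Psi_i=\Psi_{m_i,L_i}$, where $L_i\to\infty$ and $z_{m_i}/z_{m_i+L_i}$ stays bounded. Then
\[
\liminf_{i\to\infty}\frac{\|U_0\Psi_i\|^2}{\|\Psi_i\|^2}\geq\frac1{8N+4}.
\]
\end{lemma}

\begin{proof}
Normalise $\Psi_i$ to have norm one. Then $\|(\hH-1)\Psi_i\|\to0$ by~\eqref{eq:Psi}. Choose a subsequence realising the limit inferior, along which
\[
\mathbf P(\omega)=\lim_i\lambda^{-|\omega|}\ip{\Psi_i}{\omega\Psi_i}
\]
exists for every word $\omega$. These numbers are non-negative by Proposition~\ref{p:paths}. Summing over a letter added at either end of $\omega$ returns $\mathbf P(\omega)$. Thus $\mathbf P$ is the law of a stationary two-sided sequence of letters. It is invariant under time reversal, since $\mathbf P(\omega^*)=\mathbf P(\omega)$.

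Let $E$ be an event concerning finitely many steps after time $0$, and let $E^*$ be the same event for the time-reversed sequence. Then
\begin{equation}\label{eq:CS}
\mathbf P(E^*\cap E)=\lim_i\|H_E\Psi_i\|^2\geq\lim_i\ip{\Psi_i}{H_E\Psi_i}^2=\mathbf P(E)^2.
\end{equation}

Let $h(t)$ be the height relative to time $0$, and let $h_j$ be its minimum on $[jN,(j+1)N]$. Stationarity and reversal give $\mathbf P(h_0\leq h_1)\geq1/2$. By~\eqref{eq:CS}, with probability at least $1/4$ both $h_0\leq h_1$ and $h_{-1}\leq h_{-2}$. In that case some $t\in[-N,N]$ minimises $h$ on $[-2N,2N]$, and in particular on $[t-N,t+N]$. By stationarity,
\[
(2N+1)\,\mathbf P\big(h\geq h(0)\text{ on }[-N,N]\big)\geq\tfrac14.
\]
The probability on the left equals $\lim_i\|U_0\Psi_i\|^2$.
\end{proof}

\subsection{The kernel of $U_0$}

Consider a path contributing to $U_0\varphi(x,y)$, and write $\bar x=(\ell,\sigma)$. The path never removes $\bar x$. It removes the last $j$ entries of $y$, for some $j\geq0$. Let $\hat y$ list these entries in the order of removal, and let $y^-$ be the rest of $y$. The path ends in a state $(xx',y^-y')$, where $y'$ has some length $l\geq0$.

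In the word of the path, the $j$ unmatched letters $B^*$ precede the $l$ unmatched letters $B$, and no matched pair $B,B^*$ encloses any of them. Turn these $j$ closing steps into opening steps with the same entries, and subtract $\ell$ from all labels. The weight does not change. We obtain a path from $((0,\sigma),\varnothing)$ to the state
\[
S=\big((0,\sigma)(x'-\ell),\ (\hat y\,y')-\ell\big).
\]
Given $j$, this operation is a bijection onto the paths of length $N$ between these two states. Therefore
\begin{equation}\label{eq:kernel}
U_0\varphi(x,y)=\sum_{j,l}\int\psi_N(S)\,\varphi(xx',y^-y')\,dx'\,dy',
\end{equation}
where $j$ is at most the length of $y$, and the integral includes a sum over the length of $x'$.

Let $R$, $K$ and $w$ be parameters. Call a state $((x_0,\dots,x_k),(y_1,\dots,y_m))$ \emph{good} if
\begin{enumerate}
\item[(a)] $m\leq R$;
\item[(b)] consecutive terms of the sequence $0,\ell(y_1),\dots,\ell(y_m),\ell(x_k)$ differ by at most $w$;
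\item[(c)] at most $K$ of the entries $x_1,\dots,x_k$ have label at most $2w$.
\end{enumerate}
Let $U$ be the operator obtained by inserting $\ind{S\text{ is good}}$ in~\eqref{eq:kernel}.

The next lemma follows the pattern of Haagerup's inequality for free groups~\cite{Haa}. The additional point is that the labels locate the cut between $x$ and $x'$ up to $K+1$ choices.

\begin{lemma}\label{l:haag}
We have $\|U\|^2\leq C(K+1)(R+1)^3z_N$.
\end{lemma}

\begin{proof}
Let $U_{j,l}$ be the term of $U$ with given $j$ and $l$. For $\eta\in\cY$ of length $j$ put
\[
f(\eta)=\sum_\sigma\int\psi_N\big((0,\sigma)x'',\eta\,y''\big)^2\,dx''\,dy'',
\]
where $y''$ has length $l$. If $P_m$ denotes the projection on dual height $m$, then $\int f\leq C\|P_{j+l}\psi_N\|^2$. By the Cauchy--Schwarz inequality,
\[
|U_{j,l}\varphi(x,y)|^2\leq f(\hat y-\ell)\int\ind{S\text{ is good}}\,\varphi(xx',y^-y')^2\,dx'\,dy'.
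\]
Integrate over $x$, $y^-$ and $\eta=\hat y-\ell$. This gives
\[
\|U_{j,l}\varphi\|^2\leq\int f(\eta)\int\mathsf n(\eta,X,Y)\,\varphi(X,Y)^2\,dX\,dY\,d\eta,
\]
where $\mathsf n(\eta,X,Y)$ counts the decompositions $X=xx'$ for which $S$ is good. (The decomposition $Y=y^-y'$ is determined by $l$.)

We claim that $\mathsf n\leq K+1$. Let $b_1$ be the label of the last entry of $\eta$, or $0$ if $j=0$. Let $b_2$ be the label of the first entry of $y'$, or that of the last entry of $X$ if $l=0$. Neither number depends on the decomposition of $X$. Now $b_1$ and $b_2-\ell$ are consecutive terms of the sequence in (b). Hence the label $\ell$ of $\bar x$ lies in a fixed interval of length $2w$. Take the good decomposition with the shortest $x$. For any other good decomposition, the last entry of its first part is an entry of $x'$ with label at most $\ell+2w$. By (c) there are at most $K$ such entries, which proves the claim.

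Thus $\|U_{j,l}\|\leq C\sqrt{K+1}\,\|P_{j+l}\psi_N\|$. Summing over $j+l\leq R$ and using the Cauchy--Schwarz inequality once more,
\[
\|U\|\leq C\sqrt{K+1}\sum_{m\leq R}(m+1)\|P_m\psi_N\|\leq C\sqrt{K+1}\,(R+1)^{3/2}\|\psi_N\|.\qedhere
\]
\end{proof}

\subsection{Proof of the lower bound}

We apply the two lemmas twice. First take $R=K=N$ and $w=\infty$, so that $U=U_0$. Since $z_{m+1}/z_m\to1$, sequences as in Lemma~\ref{l:min} exist. Lemmas~\ref{l:min} and~\ref{l:haag} then give
\begin{equation}\label{eq:crude}
z_N\geq cN^{-5}\qquad\text{for all }N\geq1.
\end{equation}
Consequently there are infinitely many $m$ with $z_{2m}\geq2^{-6}z_m$. For such $m\geq N$ put $\Psi=\Psi_{m,m}$. By~\eqref{eq:Psi},
\begin{equation}\label{eq:Psinorm}
\|\Psi\|^2\geq cm^2z_m.
\end{equation}

Now let $N$ be large. Take $R=9\sqrt{N\log N}$ and $\Lambda=C_1\log N$, and define $w$ and $K$ by~\eqref{eq:wK}. We choose $C_1$ so that the right side of~\eqref{eq:irreg} is at most $CnN^{-3}$. We show that
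\begin{equation}\label{eq:error}
\|(U_0-U)\Psi\|^2\leq CN^{-2}\|\Psi\|^2.
\end{equation}

Call a time $t$ of the contour \emph{bad} if the next $N$ steps do not go below the height at time $t$, and the associated state $S$ is not good. This depends only on the word and the labels. Apply Proposition~\ref{p:paths} to $\ip{\psi_s}{(U_0-U)^*(U_0-U)\psi_{s'}}$ and drop the restriction imposed by the first factor. We get
\begin{equation}\label{eq:badsum}
\|(U_0-U)\Psi\|^2\leq\sum_{s,s'}z_n\,\PP_n(s+N\text{ is bad}).
\end{equation}
Here $m\leq s,s'<2m$, the sum $s+s'$ is even, and $2n=s+s'+2N$.

If $t$ is bad, then at some time in $[t,t+N]$ either the dual height differs by at least $R/3$ from its value at time $t$, or the corner is irregular. Indeed, suppose that neither happens. Then $j<R/3$ and $l<2R/3$, which gives (a). The unmatched letters $B,B^*$ cut the $N$ steps into balanced words. Consecutive terms in (b) are therefore shifted labels of points on the boundary of one face, which gives (b). If (c) failed, the first $K$ edges of the path $\bar xx'$ would have total length at most $2w$. Its vertices are visited during $[t,t+N]$ and so have degree at most $\Lambda$. The corner at time $t$ would then be irregular.

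By Lemma~\ref{l:gauss} for the dual height, the first possibility contributes to~\eqref{eq:badsum} at most
\[
\sum_{u=1}^N\ip{\Psi}{\hH^NH_{u,R/3}\hH^{N-u}\Psi}\leq4N^2e^{-R^2/18N}\|\Psi\|^2\leq4N^{-2}\|\Psi\|^2.
\]
For the second possibility fix $n$, and note that $m\leq n\leq3m$. An irregular corner affects at most $N+1$ values of $s$. By~\eqref{eq:irreg} the sum of the probabilities over $s$ is at most $CmN^{-2}$. Since $z_n\leq z_m$, the total contribution is at most $Cm^2z_mN^{-2}$. With~\eqref{eq:Psinorm} this proves~\eqref{eq:error}.

Let $m\to\infty$ through the chosen values. Lemma~\ref{l:min} and~\eqref{eq:error} show that $\|U\|^2\geq c/N$ for all large $N$. By Lemma~\ref{l:haag},
\[
c/N\leq C(\log N)^3(N\log N)^{3/2}z_N .
\]
This completes the proof of Theorem~\ref{th:count}.\qed

\section{Distances and separating cycles}\label{s:geom}

In this section $n$ is large, and $R=6\sqrt{n\log n}$. We take $\Lambda=C_2\log n$, with $C_2$ so large that the right side of~\eqref{eq:irreg} tends to zero. The numbers $w$ and $K$ are given by~\eqref{eq:wK}.

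\subsection{The two heights}

By Lemma~\ref{l:gauss} and~\eqref{eq:crude}, the probability that the height reaches $R$ is at most
\[
z_n^{-1}\sum_{t=1}^{2n}\ip{\Omega}{H_{t,R}\hH^{2n-t}\Omega}\leq Cn^7e^{-R^2/4n}=Cn^{-2}.
\]
The same holds for the dual height. Let $\mathcal G_n$ be the event that both heights stay below $R$ and that no corner is irregular. Then $\PP_n(\mathcal G_n)\to1$.

\subsection{Fundamental cycles}

An edge outside $T$ and the path in $T$ between its ends form a \emph{fundamental cycle}. The region it encloses is bounded by this edge and two geodesics, like the slices of~\cite{BG}. The main step towards Theorem~\ref{th:geom} is that all these cycles are short.

\begin{proposition}\label{p:cycles}
With probability tending to one, the ends of every edge of $M_n$ are joined by a path in $T$ with at most $h=Cn^{1/4}(\log n)^{15/4}$ edges.
\end{proposition}

We have just seen that a branch of $T^*$ has at most $R$ edges. We now apply Carne's method along the branch. It shows that the label at the tip of a slice is within about $\sqrt R$ of the label at its base.

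Put $\zeta=\lambda(1+1/n)$. A balanced word leaves $y$ unchanged and acts as an operator on $L^2(\cX)$. This operator preserves positivity, because all its auxiliary indices are summed. The sum of all balanced words $\omega$, with coefficients $\zeta^{-|\omega|}$, is the compression of $\sum_t(H/\zeta)^t$ to $\{y=\varnothing\}$. It is bounded by Lemma~\ref{l:gauss}. Let $G$ be obtained from this sum by keeping only the paths whose initial and final vertices have labels within $w$ of each other. Then $G$ is bounded and symmetric.

For $\bar x=(\ell,\sigma)$ and $\bar x'=(\ell',\sigma')$ put
\[
\kappa(x,x')=\zeta^{-2}\int\beta(\bar x,e)\beta(\bar x',e)\,de=\zeta^{-2}e^{-|\ell-\ell'|}J_{\sigma\sigma'}.
\]
Let $\Delta\in L^2(\cX^2)$ be the integral kernel of the projection on height zero. It equals $1/\pi_\sigma$ if $x=x'=((0,\sigma))$, and vanishes otherwise. On $L^2(\cX^2)$ define
\[
\cK=\kappa^{1/2}(G\otimes G)\kappa^{1/2},\qquad F_0=\kappa^{1/2}(G\otimes G)\Delta,\qquad F_j=\cK^jF_0,
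\]
where $\kappa^{1/2}$ acts by multiplication. The operator $\cK$ is bounded and self-adjoint.

These objects count the following paths. Take a balanced path starting from dual height zero, with a marked time at which the height is zero and the dual height is $j$. Cut it at the marked time, and at the steps which open and close the $j$ edges open at that time. This leaves $2j+2$ balanced pieces. Call the path \emph{admissible} if each piece changes the label by at most $w$.

Composing an operator with $G$ on both sides applies $G\otimes G$ to its kernel. Enclosing it between $\zeta^{-1}B$ and $\zeta^{-1}B^*$ multiplies its kernel by $\kappa$. By induction on $j$, the admissible marked paths, with a factor $\zeta^{-1}$ per step, therefore have total kernel $\kappa^{-1/2}F_j$.

\begin{lemma}\label{l:second}
For $0\leq j\leq R$ and integers $r\geq1$,
\[
\big\|\ind{\ell(\bar x)>rw}F_j\big\|_{L^2(\cX^2)}\leq Cn\,e^{-r^2/2R}.
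\]
\end{lemma}

\begin{proof}
For every $i\geq0$ we have $\ip{F_0}{\cK^iF_0}=\ip{\Delta}{\kappa^{-1/2}F_{i+1}}$. The right side sums over admissible marked paths that begin and end at height zero. These are complete contours with a marked time. Hence
\[
0\leq\ip{F_0}{\cK^iF_0}\leq C\sum_{m\geq0}(2m+1)Z_m\zeta^{-2m}\leq Cn^2.
\]
It follows that $\|F_0\|\leq Cn$, and that the spectral measure of $F_0$ for $\cK$ is carried by $[-1,1]$.

The function $F_0$ vanishes where $\ell(\bar x)>w$, which settles the case $j=0$. Each application of $\cK$ changes $\ell(\bar x)$ by at most $w$. Use~\eqref{eq:cheb} with $t=j$. Then $q_1(\cK)F_0$ vanishes where $\ell(\bar x)>rw$, and $\|q_2(\cK)F_0\|\leq2e^{-r^2/2j}\|F_0\|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:cycles}]
Let $r=\lceil5\sqrt{R\log n}\rceil$. Let $e\notin T$ be opened at the vertex $u$ and closed at $u'$, and let $v$ be the last common ancestor of $u$ and $u'$ in $T$. Call $e$ \emph{long} if $\ell(u)-\ell(v)>rw$.

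Between the opening and the closing of $e$ the contour is balanced. It visits $v$ and does not go below the height $i$ of $v$. Mark a visit to $v$, and let $j$ be the dual height at that time, relative to the time just after $e$ is opened. On $\mathcal G_n$ we have $j\leq R$. Moreover the marked path, viewed from $v$, is admissible, since each balanced piece begins and ends in the same face.

Let $Q_{i,j}$ be the operator on $\cH$ which sums over all such admissible marked paths for a long edge. We include the opening and closing steps, and a factor $\zeta^{-1}$ per step. This operator leaves $y$ and $x_0,\dots,x_i$ unchanged. For fixed values of these, it acts on the shifted sequence $(x_i,x_{i+1},\dots)-\ell(x_i)$ by the kernel $\ind{\ell(\bar x)>rw}\kappa^{1/2}F_j$. The Hilbert--Schmidt norm bounds the operator norm, so Lemma~\ref{l:second} gives $\|Q_{i,j}\|\leq Cne^{-r^2/2R}$.

Now sum over the numbers $s,s'$ of steps before $e$ is opened and after it is closed. Contours whose total length is not $2n$ only add non-negative terms. Therefore
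\begin{align*}
\zeta^{-2n}Z_n\,\PP_n(\mathcal G_n,\text{ some edge is long})
&\leq\sum_{s,s'\leq2n}\ \sum_{i\leq n}\ \sum_{j\leq R}\ip{(H/\zeta)^s\Omega}{Q_{i,j}(H/\zeta)^{s'}\Omega}\\
&\leq Cn^5e^{-r^2/2R}\leq Cn^{-7}.
\end{align*}
By~\eqref{eq:crude} we have $\zeta^{-2n}Z_n\geq cn^{-5}$. So with probability tending to one, $\mathcal G_n$ holds and no edge is long.

In that case, for every $e\notin T$, the paths in $T$ from $v$ to $u$ and to $u'$ have length at most $(r+1)w$. On $\mathcal G_n$ any $K$ consecutive edges of such a path have total length greater than $2w$. The two paths thus have at most $CKr\leq Cn^{1/4}(\log n)^{15/4}$ edges in total.
\end{proof}

\subsection{Proof of Theorem~\ref{th:geom}}

Work on $\mathcal G_n$ and on the event in Proposition~\ref{p:cycles}. The diameter is then at most $2R$, which is (1). The rest of the proof is deterministic; compare \cite{DK} for (2) and \cite{LT} for (3).

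For (2), write $|u|=d(o,u)$. We take for $\mathcal T$ the cactus of~\cite{CLM}. Its vertices in generation $k$ are the connected components of $\{u:|u|\geq k\}$, and each is joined to the component in generation $k-1$ which contains it. Let $\phi(u)$ be the component containing $u$ in generation $|u|$. This map is onto. It sends adjacent vertices to equal or adjacent ones, which gives the lower bound in (2). We have
\[
d_{\mathcal T}(\phi(u),\phi(v))=|u|+|v|-2k,
\]
where $k$ is the largest number such that $u$ and $v$ are connected in $\{|\cdot|\geq k\}$. Let $u'$ and $v'$ be the vertices at distance $k$ from $o$ on graph geodesics from $u$ and $v$ to $o$. It suffices to show that $d(u',v')\leq6h$.

Any path in $M_n$ passes within distance $h$ of every vertex on the path in $T$ with the same ends. To see this, replace each of its edges by the corresponding path in $T$. Let $b$ be the median of $o,u',v'$ in $T$. The vertices $u'$ and $v'$ are connected in $\{|\cdot|\geq k\}$, so $|b|\geq k-h$. The geodesic from $u'$ to $o$ contains a vertex within distance $h$ of $b$. That vertex is at distance at least $k-2h$ from $o$, and hence at most $2h$ from $u'$. So $d(u',b)\leq3h$, and in the same way $d(v',b)\leq3h$.

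For (3), assign each vertex to one of its faces. Choose a face $f$ such that every component of $T^*\setminus\{f\}$ is assigned at most half of the vertices. Remove the vertices of $f$, and the vertices on the fundamental cycles of those edges of $f$ which are not in $T$. This removes at most $\Lambda(h+2)$ vertices. Each of these cycles separates the faces in one component of $T^*\setminus\{f\}$ from all other faces. Hence the faces incident to a remaining component of $M_n$ all lie in one component of $T^*\setminus\{f\}$. This proves (3).\qed

\section{Recurrence and the spectral dimension}\label{s:local}

In this section we prove Theorem~\ref{th:local}.

\subsection{Tightness and recurrence}

Moving the root to the next corner around its vertex, or around its face, preserves $\mu_n$. So Lemma~\ref{l:deg} applies to the corner reached by any fixed sequence of such moves. If the degrees in $B_r$ are bounded by a given number, then every vertex of $B_{r+1}$ is reached by one of boundedly many sequences. By induction on $r$, the maximal degree in $B_r$ is tight for each $r$. This proves tightness.

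Gurel-Gurevich and Nachmias~\cite{GN} proved the following. Consider a local limit in distribution of finite planar graphs, each rooted at a vertex chosen with probability proportional to its degree. If the degree of the root has an exponential tail in the limit, then the limit is almost surely recurrent. Our maps are rooted in this way, and Lemma~\ref{l:deg} supplies the tail bound. Loops and multiple edges can be eliminated by subdividing every edge into three, which affects neither the hypothesis nor the conclusion. Thus every subsequential limit is recurrent.

\subsection{Lower bound on the volume}

Fix $N$ and $r$. Split the contour of $M_n$ into $\lfloor2n/N\rfloor$ blocks of $N$ steps and a remainder. Let $D$ be the number of blocks in which the height at some time differs by at least $r$ from its value at the start of the block. Using Lemma~\ref{l:gauss} for the height, put
\[
V=\sum_{u=1}^NH_{u,r}\hH^{N-u},\qquad\|V\|\leq\varepsilon:=4N^2e^{-r^2/2N}\quad\text{on }\cH_0.
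\]
In $\ip{\Omega}{\hH^{2n}\Omega}$ replace the factor $\hH^N$ of each block by $\hH^N+V$. Proposition~\ref{p:paths} gives
\[
z_n\EE_n[2^D]\leq z_0(1+\varepsilon)^{2n/N}.
\]
Since $z_n^{1/n}\to1$, Jensen's inequality yields $\limsup_nN\EE_n[D]/2n\leq2\varepsilon$.

In a block not counted by $D$, any two visited vertices are within distance $4r$ of each other in $T$. The ball of radius $4r$ around any of them therefore has volume at least $N$. The contour visits each corner once, so invariance under re-rooting gives
\[
\limsup_{n\to\infty}\mu_n\big(\vol(B_{4r})<N\big)\leq8N^2e^{-r^2/2N}.
\]
The same bound holds in every subsequential limit. For $N=\lfloor r^2/(12\log r)\rfloor$ and large $r$ it is at most $8r^{-2}$. The Borel--Cantelli lemma gives the volume bound in Theorem~\ref{th:local}.

\subsection{Upper bound on the return probability}

We use a standard estimate, compare~\cite{KM}, whose proof is recalled in the Appendix.

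\begin{lemma}\label{l:return}
On any infinite, connected, locally finite graph, for all integers $t,r\geq1$,
\[
\frac{p(2t)}{\deg(o)}\leq\frac4{\vol(B_r)}+\frac rt .
\]
\end{lemma}

Take $r=\lceil(t\log t)^{1/3}\rceil$. By the volume bound, both terms are at most $Ct^{-2/3}(\log t)^{1/3}$ for large $t$. This completes the proof of Theorem~\ref{th:local}.\qed

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{l:deg}]
Suppose that the root face has degree at least $k$. Choose $m\leq k$ of its corners, including the root corner. Add a vertex inside the face and join it to these corners. Root the new map at the new vertex, just before the edge leading to the old root corner. The old map and the chosen corners can be recovered from the new map, and the weight has been multiplied by at least $c^m$.

For the root vertex use the dual operation. It splits the vertex at $m$ chosen corners into a cycle of length $m$ bounding a new face. Giving the old spin to all vertices of the cycle shows again that the weight is multiplied by at least $c^m$.

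In either case, if $q$ is the probability that the degree is at least $k$, then
\[
\binom{k-1}{m-1}c^m\,qZ_n\leq Z_{n+m}\leq\lambda^{2m}Z_n,
\]
because $(z_n)$ is non-increasing. The binomial coefficient is at least $(k/m)^{m-1}$. Taking $m=\lceil\delta k\rceil$ with a small constant $\delta>0$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:return}]
Let $p_s(o,v)$ be the transition probabilities of the walk, and put
\[
f(v)=\big(p_{2t}(o,v)+p_{2t+1}(o,v)\big)/\deg(v).
\]
Let $\mathcal E(f)=\sum_{uv}(f(u)-f(v))^2$, where the sum is over the edges. By the spectral theorem there is a measure $\theta$ on $[-1,1]$ such that
\[
f(o)=\int x^{2t}(1+x)\,\theta(dx),\qquad\mathcal E(f)=\int(1-x^2)x^{2t}\cdot x^{2t}(1+x)\,\theta(dx).
\]
Since $(1-x^2)x^{2t}\leq1/t$, we have $\mathcal E(f)\leq f(o)/t$. As $\sum_vf(v)\deg(v)=2$, some $v\in B_r$ has $f(v)\leq2/\vol(B_r)$. The Cauchy--Schwarz inequality along a geodesic from $o$ to $v$ gives
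\[
f(o)\leq\frac2{\vol(B_r)}+\sqrt{\frac{rf(o)}t}\leq\frac2{\vol(B_r)}+\frac{f(o)}2+\frac r{2t}.
\]
Since $p(2t)/\deg(o)\leq f(o)$, the lemma follows.
\end{proof}

\end{document}
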